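\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{LEMMA}
\newtheorem{theorem}{THEOREM}
\newtheorem*{corollary}{COROLLARY}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pa}{\partial}

\begin{document}
\title{Convergent deformation quantization\\ and the derivative expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a third order deformation in the derivative expansion
which extends the Baker-Campbell-Hausdorff product, is affinely
covariant, has rational coefficients and converges on polynomials.
In four or more dimensions no covariant third order deformation
terminates on polynomials. Without covariance this obstruction
disappears in all degrees: every polynomial Poisson structure has a star
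product, equivalent to Kontsevich's, which terminates on polynomials.
\end{abstract}

PACS 02.40.Gh

\section{Introduction}

Consider $\R^N$ with coordinates $x^1,\dots,x^N$ and a Poisson bracket
\[
\{f,g\}=\omega^{ij}(x)\,\pa_if\,\pa_jg .
\]
By a star product \cite{BFFLS} we mean an associative multiplication of
formal series in $t$, with unit $1$, of the form
\begin{equation}\label{star}
f*g=fg+\frac t2\{f,g\}+\sum_{k\ge2}t^kc_k(f,g),
\end{equation}
where the operators $c_k$ are bidifferential.

Kontsevich \cite{K1} gave such a series for every $\omega$. For linear
$\omega$ there is a simpler product, built from the
Baker-Campbell-Hausdorff (BCH) series \cite{G,Kat}. Bratchikov \cite{Br}
showed that for arbitrary $\omega$ the BCH product is associative up to
terms containing second or higher derivatives of $\omega$. He called this
a second order deformation in the derivative expansion, and asked for a
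third order one, which would quantize quadratic brackets.

As a formal series, Kontsevich's product is a deformation of every order,
and versions with rational coefficients exist (see \cite{K2}). The
advantage of the BCH product is that it terminates on polynomials, so
that $t$ can be given a numerical value. Convergence of Kontsevich's
quantization of quadratic brackets is Conjecture 1 of \cite{K2}.
Matviichuk, Pym and Schedler \cite{MPS} proved it, up to equivalence, for
brackets with a suitable toric degeneration. Explicit quantizations of
quadratic brackets in three and four variables are studied in
\cite{DM,Pym}. Barmeier and Schmitt \cite{BS} obtained convergent
products for polynomial brackets under finiteness assumptions on a
reordering procedure, and certain products defined by twists are treated
in \cite{EHW}. All these results concern special classes of brackets. The
absence of general existence theorems for convergent star products is
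pointed out in \cite{EHW}.

Here we prove two such theorems. Theorem 1 gives, for each $N$, a
covariant third order deformation which extends the BCH product and
converges on polynomials. Thus one formula quantizes all brackets of
degree at most two on $\R^N$ convergently. Theorem 2 shows that for
$N\ge4$ convergence cannot be improved to termination. Theorem 3 shows
that, if covariance is given up, every polynomial bracket of any degree
has a star product which terminates on polynomials. Both constructions
use Kontsevich's formal existence theorem. They do not settle his
conjecture, which concerns one particular series.

Section 2 contains the definitions. In Sec.~3 we study a family of
quadratic algebras, and in Sec.~4 we use it to build the third order
deformation. The obstruction to termination is found in Sec.~5. Brackets
of arbitrary degree are treated in Sec.~6.

\section{Derivative expansion}

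The letters $a,b$ denote multi-indices. Let $B$ be the real polynomial
algebra in the symbols $\pa_a\omega^{ij}=-\pa_a\omega^{ji}$, divided by
the Jacobi identity and all its derivatives. Let $B_n$ be the ideal
generated by the symbols with $|a|\ge n$. We consider products of the
form (\ref{star}), with unit $1$ but not necessarily associative, given by
\begin{equation}\label{univ}
f*g=\sum_{a,b}C^{ab}\,\pa_af\,\pa_bg,\qquad C^{ab}\in B[[t]].
\end{equation}
Following \cite{Br}, we call (\ref{univ}) an \emph{$n$-th order
deformation} if all coefficients of $(f*g)*h-f*(g*h)$ lie in $B_n[[t]]$.
We call the deformation \emph{finite} if each $C^{ab}$ is a polynomial in
$t$ modulo $B_n$. We call it \emph{covariant} if it commutes with linear
changes of coordinates. It always commutes with translations.

The product of \cite{Br} is determined by
\begin{equation}\label{bch}
e^{\alpha\cdot x}\diamond e^{\beta\cdot x}
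=e^{H(\alpha\cdot x,\beta\cdot x)},\qquad
H(f,g)=f+g+\frac t2\{f,g\}+\dots,
\end{equation}
where $H$ is the BCH series of the bracket $t\{.\,,.\}$. It is a finite
covariant second order deformation.

We shall use the following criterion. Put $S=B/B_n$. The Taylor map
\[
\tau:S\to S[x],\qquad \tau(s)=\sum_a\frac{x^a}{a!}\,\pa_as,
\]
is an injective homomorphism which turns $\pa_i$ into $\pa/\pa x^i$.
Hence $\tau(\omega)$ is a Poisson structure of degree less than $n$ with
coefficients in $S$. A polydifferential operator which vanishes on
polynomials is zero. Therefore \emph{(\ref{univ}) is an $n$-th order
deformation if and only if it is associative on polynomials for the
structure $\tau(\omega)$.} By specialization it then gives a star product
for every real or complex Poisson structure of degree less than $n$.

\section{Quadratic algebras associated with Poisson brackets}

Let $V$ be the real space with basis $y^0,\dots,y^N$. We identify
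homogeneous polynomials of degree $d$ in $y$ with symmetric tensors,
$S^dV\subset V^{\otimes d}$, and denote the symmetrizer by $P$. Let
$E=\mathrm{Hom}(\Lambda^2V,S^2V)$. An element $r\in E$ is extended by
zero on $S^2V$. It can be viewed as the quadratic bivector with
components
\[
r^{\mu\nu}=r(y^\mu\otimes y^\nu-y^\nu\otimes y^\mu).
\]
Let $E_0\subset E$ be the subspace on which all $r^{0\nu}$ vanish.

Let $\cO$ be the ring of polynomial functions on $E$, let $\fm$ be the
ideal of the origin, and let $\hO$ be the $\fm$-adic completion. The
coefficients of the Jacobiator
$r^{\mu\lambda}\pa_\lambda r^{\nu\kappa}+\mathrm{cycl.}$ are quadratic
forms on $E$. They generate an ideal $J\subset\cO$. We write
$\hat J=J\hO$, and similarly for other ideals.

On $V^{\otimes d}$ let $\sigma_k$ be the transposition of the factors
$k,k+1$, let $p_k=(1-\sigma_k)/2$, and let $r_k$ be $r$ acting in these
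factors. The operator $L=\sum_kp_k$ is a sum of orthogonal projectors, so
its kernel is $S^dV$. Let $G$ be zero on $S^dV$ and inverse to $L$ on the
orthogonal complement. Put
\begin{equation}\label{Pi}
\rho=\sum_{k=1}^{d-1}r_k,\qquad \Pi_r=P\,(1-\rho G)^{-1}.
\end{equation}
We allow the entries of $r$ to lie in an ideal of a commutative
$\R$-algebra which is complete with respect to this ideal. Then the
inverse exists.

Consider, as in \cite{Dr}, the algebra $U_r$ with generators $y^\mu$ and
relations
\[
y^\mu\otimes y^\nu-y^\nu\otimes y^\mu=r^{\mu\nu}.
\]
Its component of degree $d$ is $V^{\otimes d}/\cR_d$, where
$\cR_d=\sum_k\mathrm{Im}(p_k-r_k)$. Since
\[
1-\rho G=P+\sum_k(p_k-r_k)G,
\]
we have $w-\Pi_rw\in\cR_d$ for every tensor $w$. Also $\Pi_r$ is the
identity on $S^dV$. Thus the map $S^dV\to V^{\otimes d}/\cR_d$ is onto,
and it is bijective exactly when
\begin{equation}\label{flat}
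\Pi_r(p_k-r_k)=0,\qquad k=1,\dots,d-1.
\end{equation}
We call $r$ \emph{flat} if (\ref{flat}) holds for all $d$. In this case
\begin{equation}\label{circ}
F\circ F'=\Pi_r(F\otimes F')
\end{equation}
is the product of $U_r$ written in the symmetric ordering (cf.\
\cite{G,PV}). In particular it is associative.

Let $I\subset\cO$ be generated by the entries of the matrices
$\det(1-\rho G)\,\Pi_r(p_k-r_k)$ for $d=3$ and $k=1,2$. These are
polynomials with rational coefficients. The ideal $I$ is stable under
$GL(V)$. It is also stable under $r\mapsto-r$, because reversing the
order of the tensor factors sends $p_k$ to $p_{d-k}$ and $r_k$ to
$-r_{d-k}$.

We need the following consequence of the formality theorem \cite{K1}.
There is a series (\ref{star}) with unit $1$, defined for every bivector,
whose associator has coefficients in the ideal generated by the
Jacobiator and its derivatives. Its term $c_k(f,g)$ is a real linear
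combination of expressions in $f$, $g$ and $k$ copies of the bivector, in
which every upper index is contracted with a derivative.

Apply this series, with $t=1$, to the generic bivector $\Omega\in E$ over
$\hO$. It preserves the degree in $y$. Let $m_+:S^2V\to S^2V$ and
$m_-:\Lambda^2V\to S^2V$ be its restrictions to the two parts of
$V\otimes V$, and put
\[
K(\Omega)=m_+^{-1}m_-=\Omega+O(\Omega^2).
\]
This is an invertible $GL(V)$-equivariant formal map of $E$. It preserves
$E_0$, since $y^0*F=F*y^0=y^0F$ for $\Omega\in E_0$. The next lemma is
essentially the isomorphism found in \cite[Sec.~2.3]{K2}. We prove it in
the form needed here.

\begin{lemma}\label{l1}
$K^*\hat I=\hat J$, and the generic element $r$ is flat over
$\hO/\hat I$.
\end{lemma}

\begin{proof}
Over $\hO/\hat J$ the product $*$ is associative. For $r=K(\Omega)$ the
iterated product $V^{\otimes d}\to S^dV$ vanishes on $\cR_d$. On $S^dV$
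it is the identity modulo $\fm$, hence invertible. So $S^dV\cap\cR_d=0$,
and $K(\Omega)$ is flat over $\hO/\hat J$. In particular
$K^*\hat I\subset\hat J$.

Now work over $\hO$ and apply the relations of $U_r$ twice to the
identity $[y^\mu,[y^\nu,y^\kappa]]+\mathrm{cycl.}=0$. We get a tensor
$w\in\cR_3$, quadratic in $r$, such that $Pw$ is the Jacobiator of $r$.
The entries of $\Pi_rw=Pw+O(r^3)$ lie in $\hat I$. Therefore for each
quadratic generator $j$ of $J$ the ideal $K^*\hat I$ contains an element
$j+h$ with $h\in\hat J\cap\fm^3\hO=\fm\hat J$. Nakayama's lemma gives
$K^*\hat I=\hat J$. The resulting isomorphism
$\hO/\hat I\to\hO/\hat J$ takes $r$ to $K(\Omega)$, so $r$ is flat.
\end{proof}

We shall replace $K$ by a convergent map. For this we use the classical
idea that a cone is recognized by its Euler vector field (cf.\
\cite{Sa}). Finding such a field is a linear problem, and so it has a
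polynomial solution as soon as it has a formal one.

\begin{lemma}\label{l2}
There is an odd $GL(V)$-equivariant polynomial map $v:E\to E$ with
rational coefficients such that $v(r)=r+O(r^3)$, $v(E_0)\subset E_0$, and
the vector field $v$ preserves the ideal $I$.
\end{lemma}

\begin{proof}
Let $D$ be the $\cO$-module of polynomial vector fields on $E$. Let $D_0$
consist of the fields tangent to $\gamma E_0$ for all $\gamma\in GL(V)$.
It is a graded submodule. Let $D_1$ consist of the fields preserving $I$.
It is the kernel of the $\cO$-linear map $D\to(\cO/I)^s$ which applies a
field to the $s$ generators of $I$. Both submodules are defined over $\Q$
and are stable under $\Gamma=GL(V)\times\{\pm1\}$.

Let $\hat v=r+O(r^2)$ be the image under $K$ of the Euler field of $E$.
The Euler field preserves $\hat J$, so $\hat v$ preserves $\hat I$. As
$\hO$ is a flat $\cO$-module, this means that $\hat v\in\hO D_1$. Since
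$K$ preserves every $\gamma E_0$, the homogeneous components of $\hat v$
lie in $D_0$. Hence
\[
\hat v\in\hO D_0\cap\hO D_1=\hO\,(D_0\cap D_1).
\]
Express $\hat v$ through generators of $D_0\cap D_1$ and truncate the
coefficients modulo $\fm^2$. This gives $v\in D_0\cap D_1$ with
$v=r+O(r^2)$. These conditions are linear over $\Q$, so they also have a
rational solution.

Finally, project $v$ onto the invariants of the reductive group $\Gamma$.
The projection is defined over $\Q$, preserves $D_0\cap D_1$ and the
degree, and fixes the Euler field. An invariant field is odd and so has
no quadratic term.
\end{proof}

The conditions of Lemma \ref{l2} do not involve Kontsevich's weights.
Once the degrees of $v$ and of the multipliers expressing membership in
$I$ are bounded, they form a finite linear system over $\Q$. The lemma
says that this system is solvable when the bound is large enough.

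Fix $v$. Define $\Phi=\sum_{k\ge1}\Phi_k$, with $\Phi_k:E\to E$
homogeneous of degree $k$, by
\begin{equation}\label{ode}
t\frac{d}{dt}\Phi(t\Omega)=v(\Phi(t\Omega)),\qquad \Phi_1(\Omega)=\Omega.
\end{equation}
If $v_j$ are the homogeneous components of $v$ and $[\,\cdot\,]_k$ is the
part of degree $k$, then
\begin{equation}\label{rec}
\Phi_k=\frac1{k-1}\Bigl[\,\sum_{j\ge3}v_j(\Phi_1+\dots+\Phi_{k-1})\Bigr]_k,
\qquad k\ge2.
\end{equation}

\begin{lemma}\label{l3}
The series $\Phi$ is odd and $GL(V)$-equivariant, has rational
coefficients and preserves $E_0$. It converges in a complex neighbourhood
of zero, and $\Phi(\Omega)$ is flat over $\hO/\hat J$.
\end{lemma}

\begin{proof}
The first sentence follows from (\ref{rec}) by induction. Let
$\|\cdot\|$ be the sum of the absolute values of all coefficients of a
polynomial map. By (\ref{rec}), the series $\sum\|\Phi_k\|s^k$ is
majorized by the solution of
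\[
\varphi=\|\Phi_1\|s+\sum_{j\ge3}\|v_j\|\varphi^j,\qquad\varphi(0)=0.
\]
This solution is analytic by the implicit function theorem.

By (\ref{ode}) the ideal $\Phi^*\hat I$ is stable under the Euler field.
Being closed, it contains the homogeneous components of its elements. So
it is generated by their lowest order terms. By Lemma \ref{l1} it equals
$(K^{-1}\circ\Phi)^*\hat J$. The map $K^{-1}\circ\Phi$ is tangent to the
identity and does not change lowest order terms. Hence
$\Phi^*\hat I=\hat J$, and flatness follows from Lemma \ref{l1}.
\end{proof}

\section{A third order deformation in the derivative expansion}

Let $\Omega\in E_0\otimes B$ be the homogenized second order Taylor
polynomial of $\omega$,
\[
\Omega^{ij}=\omega^{ij}(y^0)^2+\pa_k\omega^{ij}\,y^0y^k
+\frac12\,\pa_k\pa_l\omega^{ij}\,y^ky^l .
\]
Put $\varepsilon(F)=F(1,0,\dots,0)$ and
$y^a=(y^1)^{a_1}\cdots(y^N)^{a_N}$. We define
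\begin{equation}\label{main}
f\star g=\sum_{a,b}\frac{\varepsilon\bigl(\Pi_r(y^a\otimes y^b)\bigr)}{a!\,b!}
\,\pa_af\,\pa_bg,\qquad r=\Phi(t\Omega).
\end{equation}

Let us check that this is of the form (\ref{star}). Write
$r=r_{(0)}+r_{(1)}+r_{(2)}$, where the components of $r_{(s)}$ have
degree $s$ in $y^0$. Give $\omega,\pa\omega,\pa^2\omega$ the weights
$2,1,0$. Equivariance of $\Phi$ under rescalings of $y^0$ shows that
$r_{(s)}$ has weight $s$. The corresponding part $\rho_{(s)}$ of $\rho$
raises the number of factors $y^0$ in a tensor by $s$, while $G$ and $P$
preserve this number. Hence the coefficient $C^{ab}$ of (\ref{main}) has
weight $|a|+|b|$. In particular only terms with $|a|+|b|\le2k$ occur at
order $t^k$.

Since $\Pi_r$ fixes symmetric tensors, $C^{00}=1$ and $C^{a0}=C^{0a}=0$
for $a\ne0$. Finally $\Pi_r(y^i\otimes y^j)=y^iy^j+\frac12r^{ij}$, so
that $f\star g=fg+\frac t2\{f,g\}+O(t^2)$.

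\begin{theorem}\label{t1}
Formula (\ref{main}) is a covariant third order deformation with rational
coefficients. Modulo $B_2$ it coincides with the BCH product (\ref{bch}).

There is $\delta>0$, depending only on $N$, with the following property.
For $d=|a|+|b|\ge1$, the coefficient $C^{ab}$ is a polynomial in $t\omega$
and $t\pa\omega$. Its coefficients are functions of $q=t\pa^2\omega$
which are meromorphic for $|q|<\delta$ and holomorphic for
$|q|<\delta d^{-5}$.
\end{theorem}

\begin{proof}
Covariance and rationality follow from (\ref{Pi}) and Lemma \ref{l3}.

\emph{Associativity.} We use the criterion of Sec.~2 with $S=B/B_3$. Over
$S$ the bivector $\Omega$ is the homogenization of $\tau(\omega)$, so it
satisfies the Jacobi identity. By Lemma \ref{l3}, $r$ is flat over
$S[[t]]$, and the product (\ref{circ}) is associative. Since $r\in E_0$,
the element $y^0$ is central in $U_r$. The symmetric tensor $y^0F$ is the
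average of the tensors obtained by inserting $y^0$ into $F$. Therefore
\begin{equation}\label{y0}
y^0\circ F=F\circ y^0=y^0F.
\end{equation}

Extend the scalars to $S[x][[t]]$, and let $\gamma$ be the linear map
$y^0\mapsto y^0$, $y^i\mapsto y^i+x^iy^0$. The components of
$\gamma\cdot\Omega$ are $\Omega^{ij}(y^0,y+xy^0)$, that is,
$\gamma\cdot\Omega=\tau(\Omega)$. By equivariance
$\gamma\cdot r=\tau(r)$. Thus $\gamma$ carries $\circ$ to the product
$\circ'$ defined by $\tau(r)$, and $\circ'$ also satisfies (\ref{y0}).

Any polynomials $f,g$ can be written as $f(x)=F(1,x)$, $g(x)=F'(1,x)$
with $F,F'$ homogeneous. Then
\[
\gamma F=\sum_a\frac{\pa_af(x)}{a!}\,(y^0)^{\deg F-|a|}\,y^a ,
\]
and likewise for $F'$. Using (\ref{y0}) we obtain
\begin{equation}\label{hom}
\begin{split}
(F\circ F')(1,x)&=\varepsilon\bigl(\gamma(F\circ F')\bigr)
=\varepsilon(\gamma F\circ'\gamma F')\\
&=\sum_{a,b}\tau(C^{ab})\,\pa_af\,\pa_bg=f\star g .
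\end{split}
\end{equation}
So $\star$ is associative for $\tau(\omega)$.

\emph{Reduction modulo $B_2$.} In this case all nonzero entries of
$\Omega$ have positive weight. The entries of $r$ have weight at most
two, so $\Phi_k(\Omega)=0$ for $k\ge3$ and $r=t\Omega$. By (\ref{hom}),
affine functions $l,l'$ satisfy $l\star l'-l'\star l=t\{l,l'\}$, and this
is again an affine function. Also $l^{\star k}=l^k$, because a tensor
power of a vector is symmetric. Thus $\star$-exponentials of affine
functions are ordinary exponentials, and the BCH formula gives
(\ref{bch}).

\emph{Convergence.} By the weight count and Lemma \ref{l3}, $r_{(0)}$
depends only on $q$, and $r_{(1)},r_{(2)}$ are polynomials in
$t\omega,t\pa\omega$. All three are holomorphic in $q$ on a ball
$|q|<\delta$. On $V^{\otimes d}$ we have the finite expansion
\[
(1-\rho G)^{-1}=\sum_{k=0}^d\bigl(Q(\rho_{(1)}+\rho_{(2)})G\bigr)^kQ,
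\qquad Q=(1-\rho_{(0)}G)^{-1}.
\]
The matrix $Q$ is meromorphic on this ball, with a denominator equal to
$1$ at $q=0$.

It remains to locate the poles. A tensor $w$ orthogonal to $S^dV$ is the
average of $w-\sigma w$ over all permutations $\sigma$. Each $\sigma$ is
a product of at most $d^2/2$ transpositions $\sigma_k$. Hence
\[
|w|\le d^2\max_k|p_kw|\le d^2\langle Lw,w\rangle^{1/2}.
\]
So the operator norm of $G$ is at most $d^4$, and that of $\rho_{(0)}G$
is at most $d^5$ times the norm of $r_{(0)}$. As $r_{(0)}=O(|q|)$, we can
decrease $\delta$, independently of $d$, so that this bound is less than
$1$ for $|q|<\delta d^{-5}$.
\end{proof}

Suppose that $\omega$ has degree at most two, so that $\pa^2\omega$ is
constant. Then (\ref{main}) is a star product. For polynomials $f,g$ it
converges for small $t$, and $\deg(f\star g)\le\deg f+\deg g$ by
(\ref{hom}). By meromorphic continuation it defines an associative
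product on all of $\C[x]$ for every $t$ with $|t\pa^2\omega|<\delta$,
apart from at most countably many values.

\section{An obstruction to finite deformations}

Unlike the BCH product, (\ref{main}) contains infinite series in $t$ even
for polynomial $f,g$. This cannot be avoided.

\begin{theorem}\label{t2}
For $N\ge4$ there is no finite covariant third order deformation. More
precisely, in a covariant third order deformation the coefficients
$C^{ab}$ with $|a|=|b|=1$ cannot all be polynomial in $t$ modulo $B_3$.
\end{theorem}

\begin{proof}
Suppose that they are. Covariance is a polynomial identity, so it holds
also for complex brackets and complex linear maps. Denote four of the
coordinates by $x_0,\dots,x_3$, and let the others have zero brackets.
Let $(i,j,k)$ run over the cyclic permutations of $(1,2,3)$. Consider
Sklyanin's bracket \cite{Sk} in the form
\[
\{x_0,x_i\}=2\lambda_ix_jx_k,\qquad \{x_j,x_k\}=2\lambda_ix_0x_i .
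\]
It satisfies the Jacobi identity when $\lambda$ lies on the cone
$\mathcal C=\{\lambda_1^2+\lambda_2^2+\lambda_3^2=0\}\subset\C^3$.

The bracket is invariant under a common rescaling of $x_0,\dots,x_3$ and
under rescalings of the other coordinates. Hence $x_\mu*x_\nu$ is a
quadratic form in $x_0,\dots,x_3$. The bracket is also invariant under
changing the signs of two of these four coordinates, and under the maps
\[
\gamma_i:\ (x_0,x_i,x_j,x_k)\mapsto
(x_i,\,-\sqrt{-1}\,x_0,\,\sqrt{-1}\,x_k,\,x_j).
\]
Let $[.\,,.]$ and $[.\,,.]_+$ be the commutator and the anticommutator of
$*$. The sign changes force $[x_0,x_i]$ and $[x_j,x_k]_+$ into the span
of $x_0x_i$ and $x_jx_k$. Both are multiplied by $\sqrt{-1}$ under
$\gamma_i$, so both are multiples of $x_jx_k$. Their ratio
$u_i=\lambda_it+O(t^2)$ is a rational function of $(t,\lambda)$. We get
\[
[x_0,x_i]=u_i[x_j,x_k]_+,\qquad [x_j,x_k]=u_i[x_0,x_i]_+,
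\]
where the second relation is the image of the first under $\gamma_j$.

In any associative algebra $[x_i,[x_0,x_i]_+]=-[x_i,[x_0,x_i]]_+$.
Therefore
\[
[x_i,[x_j,x_k]]=-u_i^2\,[x_i,[x_j,x_k]_+]_+ .
\]
With $Z_i=x_i*x_j*x_k+x_k*x_j*x_i$ this reads
$(1+u_i^2)Z_i=(1-u_i^2)Z_j$. Since $Z_i=2x_1x_2x_3+O(t)$ is nonzero,
$\prod(1+u_i^2)=\prod(1-u_i^2)$. This is Sklyanin's condition
\begin{equation}\label{K3}
u_1^2+u_2^2+u_3^2+u_1^2u_2^2u_3^2=0 .
\end{equation}

Equation (\ref{K3}) defines a surface $Y$ of degree $(2,2,2)$ in
$(\mathbb P^1)^3$. It is invariant under inverting any two of the $u_i$,
and it does not contain $(\infty,0,0)$ or its permutations. Hence such
inversions move every point of $Y$ into $\C^3$. A singular point in
$\C^3$ satisfies $u_i(1+u_j^2u_k^2)=0$ for all $i$. If one $u_i$
vanishes, then all do. Otherwise all $u_i^2$ equal a number $s$ with
$s^2=-1$, and the left side of (\ref{K3}) is $2s\ne0$. The origin is an
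ordinary double point. Thus $Y$ is a connected anticanonical surface with
only ordinary double points. By adjunction its minimal resolution, a K3
surface, has a nonzero holomorphic 2-form. So $Y$ is not unirational.

On the other hand, $u$ is a rational map from the rational variety
$\C\times\mathcal C$ to $Y$. The tangent cone at zero of the closure of
its image contains the surface $\mathcal C$. So the map is dominant,
which is a contradiction.
\end{proof}

\section{Poisson structures of arbitrary degree}

We now give up covariance and treat one Poisson structure at a time. Let
$A=\R[x]$, let $\omega\ne0$ be a polynomial Poisson structure, and let
$*$ be a star product for $\omega$ with polynomial coefficients, for
example Kontsevich's. Write $\tilde A$ for the algebra $(A[[t]],*)$. We
call $*$ \emph{symmetric} if $c_k(f,g)=(-1)^kc_k(g,f)$ for all $k$.

Infinite series in $t$ appear in the relations between the generators
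$x^i$ of $\tilde A$. We remove them by passing to generators which
satisfy no relations at all. The passage is a Baire category argument, of
the kind often used to produce free subgroups.

\begin{lemma}\label{l4}
There are elements $z^i\in x^i+t^2A[[t^2]]$, $i=1,\dots,N$, such that the
words $z^{i_1}*\dots*z^{i_n}$, $n\ge0$, are linearly independent over
$\R[[t]]$.
\end{lemma}

\begin{proof}
We first show that $\tilde A$ satisfies no polynomial identity. By
Posner's theorem \cite{Ro}, a prime algebra with a polynomial identity
becomes finite dimensional over the fraction field of its centre when the
nonzero central elements are inverted. The algebra $\tilde A$ has no zero
divisors. So an identity would make $x^i$ a root of a nonzero polynomial
with central coefficients. Divide this polynomial by the highest possible
power of $t$ and put $t=0$. We find that $x^i$ is a root in $A$ of a
nonzero polynomial $\pi$ whose coefficients are Casimir functions. If
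$\pi$ has the least possible degree, then $\pi'(x^i)\neq0$ and
$0=\{\pi(x^i),x^j\}=\pi'(x^i)\omega^{ij}$. This gives $\omega=0$, which
is false.

Fix $n$, and let $u_1,\dots,u_s$ be the words of length at most $n$ in
$N$ letters. There is $w\in A^N$ such that $u_1(w),\dots,u_s(w)$ are
independent over $\R[[t]]$. Indeed, otherwise the nonzero noncommutative
polynomial
\[
\sum_\sigma\mathrm{sgn}(\sigma)\,
u_{\sigma(1)}(w)*h*u_{\sigma(2)}(w)*h*\dots*h*u_{\sigma(s)}(w)
\]
vanishes for all $w\in A^N$, $h\in A$. Linearization gives a nonzero
multilinear polynomial which vanishes on $A$, and hence on $\tilde A$.

The set $\mathcal Z$ of tuples $z$ with $z^i\in x^i+t^2A[[t^2]]$ is
complete in the $t$-adic metric. Let $\mathcal Z_n$ be the subset on
which $u_1(z),\dots,u_s(z)$ are independent. Expand these elements in the
monomials $x^a$. Independence means that some $s\times s$ minor of the
matrix of coefficients is nonzero, so $\mathcal Z_n$ is open. Choose a
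minor $\Delta$ with $\Delta(w)\ne0$. For any $z\in\mathcal Z$ the
expression $\Delta(z+\lambda(w-z))$ is a polynomial in $\lambda$ over
$\R[[t]]$, nonzero at $\lambda=1$. It is therefore nonzero at
$\lambda=t^{2k}$ for all large $k$. Hence $\mathcal Z_n$ is dense. By
Baire's theorem the sets $\mathcal Z_n$ have a common point.
\end{proof}

\begin{lemma}\label{l5}
There are linear maps $\theta_k:A\to A$ such that
$\theta=1+\sum_{k\ge1}t^k\theta_k$ fixes $1$ and $M=\theta(A[t])$ is a
subalgebra of $\tilde A$. If $*$ is symmetric, $\theta$ can be chosen
even in $t$.
\end{lemma}

\begin{proof}
Let $F_n\subset\tilde A[t^{-1}]$ be the $\R[t,t^{-1}]$-span of the words
$u_l(z)$ of length at most $n$. Put $M_n=F_n\cap\tilde A$ and
$M=\bigcup M_n$. Then $M$ is an $\R[t]$-subalgebra and $M_0=\R[t]$.

Let $\Delta(z)$ be a nonzero minor as above, of order $\nu$ in $t$. If
$\sum\xi_lu_l(z)\in M_n$, Cramer's rule gives $\Delta(z)\xi_l\in\R[[t]]$.
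As $\xi_l$ is a Laurent polynomial, $\xi_l\in t^{-\nu}\R[t]$. So $M_n$ is
finitely generated over $\R[t]$. The quotient $M_{n+1}/M_n$ embeds in
$F_{n+1}/F_n$, so it has no torsion and is free. Hence $M$ has a basis
$e_0=1,e_1,e_2,\dots$ over $\R[t]$.

The map $M\to A$ which sets $t=0$ has kernel $M\cap t\tilde A=tM$. It is
onto, because every monomial is the image of a word. So the images
$\bar e_l$ of the $e_l$ form a basis of $A$, and we put
$\theta(\bar e_l)=e_l$.

If $*$ is symmetric, then $t\mapsto-t$ is an antiautomorphism which fixes
the $z^i$ and so preserves $M_n$. Thus $M_n=M_n^+\oplus tM_n^+$, where
$M_n^+$ consists of the even elements. The same argument, applied to the
$\R[t^2]$-modules $M_n^+$, gives a basis of even elements.
\end{proof}

The maps $\theta_k$ need not be differential operators. To correct them
we use a known property of infinite dimensional spaces (for Hilbert
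spaces see \cite{PT}). Its proof is the Eilenberg swindle.

\begin{lemma}\label{l6}
Let $W\subset A$ be a finite dimensional subspace. Every linear map
$X:A\to A$ vanishing on $W$ is a finite sum of linear maps $X_l$
vanishing on $W$ with $X_l^2=0$.
\end{lemma}

\begin{proof}
Write $A=W\oplus U\oplus U'$ with $U,U'$ infinite dimensional. The
off-diagonal blocks of $X$ have the required form. By symmetry it is
enough to treat the diagonal block $\xi$ on $U$. Identify $U'$ with
$U\oplus U\oplus\cdots$. On $U\oplus U'$ we have
\[
\mathrm{diag}(\xi,0,0,\dots)=
\mathrm{diag}(\xi,-\xi,\xi,-\xi,\dots)+\mathrm{diag}(0,\xi,-\xi,\xi,\dots).
\]
After regrouping, each term on the right is the direct sum of a zero map
and a map of the form
\[
\begin{pmatrix}\eta&0\\0&-\eta\end{pmatrix}=
\begin{pmatrix}\eta&-\eta\\ \eta&-\eta\end{pmatrix}+
\begin{pmatrix}0&\eta\\0&0\end{pmatrix}+
\begin{pmatrix}0&0\\-\eta&0\end{pmatrix}.
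\]
The last three matrices have square zero.
\end{proof}

\begin{theorem}\label{t3}
Let $*$ be a star product with polynomial coefficients for a nonzero
polynomial Poisson structure, and let $m\ge1$. There are differential
operators $T_k$ with polynomial coefficients such that
$T=1+\sum_{k\ge m}t^kT_k$ fixes $1$ and the equivalent product
\[
f*'g=T^{-1}(Tf*Tg)
\]
is a polynomial in $x$ and $t$ for all polynomials $f,g$. If $*$ is
symmetric, $*'$ can be chosen symmetric.
\end{theorem}

\begin{proof}
Starting from $\theta^{(1)}=\theta$, we construct series
$\theta^{(k)}=1+\sum_jt^j\theta^{(k)}_j$ which fix $1$, map $A[t]$ onto
$M$, and have $\theta^{(k)}_j=T_j$ for $j<k$. Suppose that $\theta^{(k)}$
is given.

If $k<m$, put $W_k=\R\cdot1$ and $T_k=0$. If $k\ge m$, let $W_k$ be the
space of polynomials of degree at most $d_k$. Here $d_k$ exceeds the
earlier bounds and is so large that
\[
e_0,\dots,e_k\in\theta^{(k)}(W_k[t]).
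\]
Let $T_k=\sum_{|a|\le d_k}T_k^a(x)\pa_a$ be the operator which agrees with
$\theta^{(k)}_k$ on $W_k$. Its polynomial coefficients are found by
induction on $|a|$ from its values on the $x^a$.

In both cases $T_k-\theta^{(k)}_k$ vanishes on $W_k$. Write it as
$\sum X_l$ by Lemma \ref{l6} and put
\[
\theta^{(k+1)}=\theta^{(k)}\prod_l(1+t^kX_l).
\]
Each factor is an automorphism of $A[t]$, with inverse $1-t^kX_l$, and is
the identity on $W_k[t]$. So $\theta^{(k+1)}$ has the required
properties.

For $j\ge k$ the series $\theta^{(j)}$ agrees with $\theta^{(k)}$ on
$W_k[t]$, and it agrees with $T$ modulo $t^j$. Hence $T=\theta^{(k)}$ on
$W_k[t]$. It follows that $T(A[t])$ is contained in $M$ and contains
every $e_l$, so $T(A[t])=M$. As $M$ is a subalgebra, $f*'g\in A[t]$.

In the symmetric case we start from an even $\theta$, and take $T_k=0$
and $\theta^{(k+1)}=\theta^{(k)}$ for odd $k$. Then $T$ is even and $*'$
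is symmetric.
\end{proof}

The product $*'$ agrees with $*$ modulo $t^m$. We take $m\ge2$, so that
it has the form (\ref{star}). For $\omega=0$ we let $*'$ be the pointwise
product.

\begin{corollary}
For every polynomial Poisson structure on $\R^N$ there is a Fr\'echet
space of entire functions, containing $\C[x]$ as a dense subspace, to
which $*'$ extends as a continuous associative product for every
$t\in\C$. The product of any two elements is an entire function of $t$.
\end{corollary}

\begin{proof}
For $f=\sum f_ax^a$ put $\|f\|_p=\sum|f_a|\,w_p(|a|)$. Here $w_1=1$, and
$w_{p+1}(n)$ is the maximum of $(p+1)^n$ and of the numbers
$\|x^a*'x^b\|_p$ with $|a|,|b|\le n$ and $|t|\le p$. It is finite by
Theorem \ref{t3}. Since all weights are at least $1$,
\[
\|f*'g\|_p\le\|f\|_{p+1}\|g\|_{p+1}\qquad\mbox{for }|t|\le p .
\]
So the product extends to the completion of $\C[x]$ in these norms, and
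it is a locally uniform limit of polynomials in $t$. The completion
consists of entire functions because $w_p(n)\ge p^n$.
\end{proof}

By continuity, the value of the extended product at $t=0$ is $fg$, and the
derivative of the commutator at $t=0$ is $\{f,g\}$. With
$t=\sqrt{-1}\,\hbar$ we obtain a strict deformation quantization in the
sense of \cite{BS} for every polynomial Poisson structure.

This generality has a price. For a numerical $t\ne0$ the algebra
$(\C[x],*')$ is a specialization of $M[t^{-1}]=\bigcup F_n$, so it is a
free algebra on $N$ generators. In particular it does not obey the degree
bound satisfied by (\ref{main}). Moreover, $T$ is chosen separately for
each $\omega$, so $*'$ is not given by a universal formula (\ref{univ}).

\section{Conclusion}

We have extended the BCH product to a convergent covariant third order
deformation, and shown that in four or more dimensions no such
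deformation is finite. We have also shown that every polynomial Poisson
structure has a star product which terminates on polynomials. Convergence
on polynomials by itself therefore places no restriction on the
equivalence class of a star product with polynomial coefficients and
nonzero bracket.

We have no closed expression for the vector field $v$, and we do not know
whether convergent covariant deformations of order four or higher exist.

\end{document}
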